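# Flat Newman polynomials and rank-one transformations with Lebesgue spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a probability-preserving rank-one transformation with simple Lebesgue spectrum. This disproves the conjecture that rank one forces singular spectrum. We also answer Bourgain's question on exponential sums: the largest $L^1$ norm of a sum of $n$ distinct characters of the circle is $(1-o(1))\sqrt n$, and so is the largest Mahler measure. The construction further gives a conservative ergodic transformation of the real line with simple Lebesgue spectrum, and an ergodic probability-preserving transformation whose spectrum is absolutely continuous but not Lebesgue.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$, $e(t)=e^{2\pi it}$ and $[N]=\{0,\dots,N-1\}$. Let $\|y\|$ be the distance from $y$ to $\mathbb Z$. Tori carry Haar probability measure.

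### Previous results

In his paper on the spectra of rank-one transformations, Bourgain [3] introduced
$$\beta_n=\sup_{A\subset\mathbb Z,\ |A|=n}\ \frac1{\sqrt n}\int_{\mathbb T}\Big|\sum_{a\in A}e(ay)\Big|\,dy .$$
He proved $\beta_n\le 1-c(\log n)/n$ and asked whether $\sup_{n>1}\beta_n<1$. Aistleitner [2] obtained the asymptotic lower bound $\sqrt\pi/2=0.886\ldots$. Sanders [16] recently proved $\limsup\beta_n\ge0.953\ldots$.

Preprints of el Abdalaoui [1] assert that lifts of Singer difference sets give $\sup_{n>1}\beta_n=1$, with consequences for Mahler measure and for transformations of infinite measure spaces. However, Sanders [16, §5] proves that the normalized $L^1$ norms of these lifts are bounded away from $1$.

A positive answer to Bourgain's question would imply that every rank-one transformation has singular spectrum. Singularity was proved for almost all Ornstein transformations by Bourgain [3], and for staircases by Klemes [9]. Klemes and Reinhold [10] proved it whenever the cutting numbers satisfy $\sum N_n^{-2}=\infty$, and they conjectured it in general. The survey [6] calls this "the most important question of this theory".

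Rank-one transformations have simple spectrum, so the question is tied to Banach's problem on simple Lebesgue spectrum. Prikhod'ko [14] treated that problem for flows. OpenAI [13] recently solved its probability-preserving form with a diffeomorphism of $\mathbb T^3$, obtained as a limit of integrable twists. The theorem of [13] makes no assertion about rank. OpenAI [12] also constructed flat polynomials with coefficients $\pm1$.

### New results

The Mahler measure of a polynomial $F$ is $M(F)=\exp\int\log|F|$, the integral being over the torus.

**Theorem 1.** *We have $\beta_n\to1$. More precisely, for every $\varepsilon>0$ there is $C$ such that, for all large $n$, some set $A\subset[0,Cn]$ of $n$ integers satisfies*
$$\int_{\mathbb T}\Big|\sum_{a\in A}e(ay)\Big|\,dy\ge(1-\varepsilon)\sqrt n .$$
*Moreover, $\sup_{|A|=n}M\big(\sum_{a\in A}z^a\big)=(1-o(1))\sqrt n$.*

**Theorem 2.**

(a) *There is a rank-one transformation of a probability space with simple Lebesgue spectrum on the orthogonal complement $L^2_0$ of the constants.*

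(b) *There is a conservative ergodic rank-one transformation $T$ of $\mathbb R$, preserving Lebesgue measure, with simple Lebesgue spectrum. Thus $(f\circ T^n)_{n\in\mathbb Z}$ is an orthonormal basis of $L^2(\mathbb R)$ for some $f$.*

Part (a) disproves the Klemes–Reinhold conjecture. The transformation is mixing and of rank one, so by King's theorem [8] it also has minimal self-joinings. Part (b) answers Banach's question in the real-line form recorded by Ulam [17].

**Theorem 3.** *For every $\delta>0$ there are a rank-one transformation of a probability space and a set $E\subset\mathbb T$ with $0<|E|<\delta$ such that the spectrum on $L^2_0$ is simple, with spectral type $1_E(y)\,dy$.*

I know of no earlier ergodic probability-preserving transformation, of any rank, whose spectral type on $L^2_0$ is absolutely continuous but not Lebesgue. See [6, 7] for the general realization problem.

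All three theorems come from one statement about graphs of bounded integer sequences. For $s:[N]\to\mathbb Z$ put
$$Q_s(x,y)=\frac1{\sqrt N}\sum_{j\in[N]}e\big(jx+s(j)y\big).$$
For every $y$, the function $Q_s(\cdot,y)$ has $L^2$ norm $1$.

**Theorem 4.** *Let $\omega:\mathbb T\to[0,1]$ be continuous and even, and let $0<\varepsilon<1/4$. There is an integer $H\ge1$ such that, for every sufficiently large $N$, some $s:[N]\to\{0,\dots,H\}$ satisfies*
$$\Big|\int_{\mathbb T}|Q_s(x,y)|\,dx-\omega(y)\Big|\le\varepsilon\qquad\text{whenever }\|y\|\ge\varepsilon .$$

Theorems 1 and 2 use only $\omega\equiv1$. The independence of $H$ from $N$ will keep the invariant measure finite. The uniformity in $y$ will exclude a singular component.

### Method and credit

Three ideas are taken from [12]:

- sampling a function on a torus along a piecewise quadratic sequence;
- tuning the curvatures as in Step 1 of §3;
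- positioning the resulting spectra by a hypergraph matching.

No theorem of [12] is assumed.

Flat polynomials with coefficients $\pm1$ correspond to the single value $y=1/2$ in Theorem 4. We need one sequence that works for a continuum of $y$, and so we cannot give each Fourier mode its own part of the spectrum. Instead we construct an integer-valued $f$ on $\mathbb T^k$ such that each Fourier coefficient of $e(yf)$ has, essentially, constant modulus on one interval of $y$ and vanishes elsewhere. Modes that are never active for the same $y$ can then share spectrum. Allocating it becomes a colouring problem for intervals, which the greedy algorithm solves without loss.

The proofs give no useful rate of convergence.

## 2. Preliminaries

We use the following observation several times. If $w_i\ge0$ are finitely many functions with disjoint supports, then for any functions $F_i$ and scalars $c_i$,
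$$\Big\|\,\Big|\sum_i c_iF_i\Big|-\sum_i|c_i|w_i\Big\|_2\le\sum_i|c_i|\,\big\|\,|F_i|-w_i\big\|_2. \tag{2.1}$$
To see this, replace $F_i$ by the function with the same argument and with modulus $w_i$. We also use $|\sqrt u-\sqrt v|^2\le|u-v|$ for $u,v\ge0$.

The next two facts about quadratic phases are classical.

**Lemma 2.1.** *Fix $\beta\in\mathbb R$ and $0<|\alpha|\le1/2$, and let*
$$C_n(x)=n^{-1/2}\sum_{m\in[n]}e\Big(\beta m+\frac{\alpha m^2}{2n}-mx\Big).$$
*Then $|C_n|\to|\alpha|^{-1/2}1_{\beta+\alpha[0,1]}$ in $L^2(\mathbb T)$.*

*Proof.* For $0\le h<n$,
$$\int|C_n(x)|^2e(hx)\,dx=e\Big(\beta h+\frac{\alpha h^2}{2n}\Big)\frac1n\sum_{m\in[n-h]}e(\alpha hm/n).$$
For fixed $h$ this tends to $\int_0^1e(h(\beta+\alpha u))\,du$. For $h\ge1$ its modulus is at most $1/(2|\alpha|h)$. Dominated convergence in $\ell^2(\mathbb Z)$ gives $|C_n|^2\to|\alpha|^{-1}1_{\beta+\alpha[0,1]}$ in $L^2$, hence in $L^1$. Now take square roots. ∎

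**Lemma 2.2.** *Let $w(m)=\int_0^1e(\beta u+\alpha u^2/2-mu)\,du$. As $|\alpha|\to\infty$, uniformly in $\beta\in\mathbb R$,*
$$\big\|\,|w|-|\alpha|^{-1/2}1_{\beta+\alpha[0,1]}\big\|_{\ell^2(\mathbb Z)}\to0 .$$

*Proof.* Complete the square and use the Fresnel integral $|\int_{\mathbb R}e(\pm v^2/2)\,dv|=1$. This gives $|w(m)|=(1+o(1))|\alpha|^{-1/2}$, uniformly for $m\in\beta+\alpha[0,1]$ at distance at least $|\alpha|^{3/4}$ from the endpoints. So the two nonnegative sequences have inner product at least $1-o(1)$. Both have norm $1+o(1)$, the first by Parseval. ∎

The next lemma passes from several variables to one. Put $\Gamma_D(x)=(x,Dx,\dots,D^{d-1}x)\in\mathbb T^d$.

**Lemma 2.3.** *Fix $d$ and a Riemann integrable function $W$ on $\mathbb T^d$. Let $D\to\infty$ along a sequence of integers. Then $\int_{\mathbb T}W\circ\Gamma_D\to\int W$. If $G_D$ are trigonometric polynomials of degree at most $D$ in each variable and $G_D\to W$ in $L^1(\mathbb T^d)$, then*
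$$\|(G_D-W)\circ\Gamma_D\|_{L^1(\mathbb T)}\to0 .$$

*Proof.* Divide $\mathbb T^d$ into $D^d$ half-open cubes of side $1/D$. By base-$D$ expansion, the preimage of each under $\Gamma_D$ has measure $D^{-d}$. This proves the first claim.

On an interval $I$ we have $\sup_I|G|\le|I|^{-1}\int_I|G|+\int_I|G'|$. Applying this in each variable gives, on each cube $C$,
$$\sup_C|G|\le\sum_{J\subset\{1,\dots,d\}}D^{d-|J|}\int_C|\partial_JG| .$$
If $G$ has degree at most $D$ in each variable, Bernstein's inequality gives $\|\partial_JG\|_1\le(2\pi D)^{|J|}\|G\|_1$. Hence $\|G\circ\Gamma_D\|_1\le(1+2\pi)^d\|G\|_1$.

Fix a trigonometric polynomial $W'$. Apply this bound to $G_D-W'$, and the first claim to $|W-W'|$. We obtain
$$\limsup\|(G_D-W)\circ\Gamma_D\|_1\le\big((1+2\pi)^d+1\big)\|W-W'\|_1 ,$$
and the right side can be made arbitrarily small. ∎

Finally we quote Kahn's form of the Frankl–Rödl–Pippenger theorem. Given nonnegative weights on the edges of a hypergraph, the *load* of a vertex is the total weight of the edges containing it.

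**Theorem 2.4** (Kahn [5, Theorem 1.2]). *For every $r$ and $\eta>0$ there is $\gamma>0$ with the following property. Suppose the edges of a finite $r$-uniform hypergraph carry nonnegative weights of total $B$. Suppose that every load is at most $1$, and that the edges containing any two given distinct vertices have total weight less than $\gamma$. Then there are at least $(1-\eta)B$ pairwise disjoint edges.*

## 3. Allocating spectrum to characters

A vector in $\mathbb Z^k$ is *primitive* if its coordinates have greatest common divisor $1$. Let $\mathcal C=\{\pm1,\dots,\pm K\}$ be a set of colours.

**Proposition 3.1.** *Let $k\ge2$, and let $S=-S\subset\mathbb Z^k$ be a finite set of primitive vectors. For $a\in S$ let $J_a\subset\mathcal C$ be nonempty, with $J_{-a}=-J_a$, and put $\rho_a=|J_a|/(2K)$. For every $0<\eta<1$ there are maps $\phi_N:[N]\to\mathbb T^k$, $N\geq1$, with the following properties.*

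(a) *For every Riemann integrable $W$ we have $\frac1N\sum_jW(\phi_N(j))\to\int W$.*

(b) *Put $P_a(x)=N^{-1/2}\sum_{j\in[N]}e(a\cdot\phi_N(j)-jx)$. For all large $N$, whenever $S'\subset S$, the sets $J_a$ $(a\in S')$ are pairwise disjoint, and $\sum_{a\in S'}|c_a|^2\le1$, we have*
$$\Big|\,\Big\|\sum_{a\in S'}c_aP_a\Big\|_1-\sum_{a\in S'}|c_a|\sqrt{\rho_a}\,\Big|\le2\eta .$$

*Proof.* Write $S=\{\pm a_1,\dots,\pm a_r\}$, enlarging $S$ if necessary so that $r\ge2$. By primitivity, the $a_i$ are pairwise linearly independent. Write $J_i$ and $\rho_i$ for $J_{a_i}$ and $\rho_{a_i}$.

**Step 1: curvatures.** Let $d=r+k$. We find $v_1,\dots,v_d\in\mathbb Z^k$ spanning $\mathbb R^k$ such that all the integers $\ell_{il}=a_i\cdot v_l$ are nonzero and the products $V_i=\prod_l|\ell_{il}|$ satisfy
$$\min_i\rho_i/V_i>(1-\eta)\max_i\rho_i/V_i. \tag{3.1}$$

For $l\le r$ choose $u_l\in\mathbb R^k$ orthogonal to $a_l$ but to no other $a_i$. Let $u_{r+1},\dots,u_d$ be a basis of $\mathbb R^k$ with no member orthogonal to any $a_i$. Put $v_l=u_l$ for $l>r$, and
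$$v_l=u_l+\frac{\tau\rho_l}{|a_l|^2\prod_{m\ne l}|a_l\cdot u_m|}\,a_l\qquad(l\le r).$$
Then $V_i/\tau\to\rho_i$ as $\tau\downarrow0$. So for small $\tau$ all the requirements hold except integrality. These requirements are open and invariant under a common dilation. We may therefore make the $v_l$ rational and clear denominators.

**Step 2: tiles.** Let $L$ be a positive common multiple of the $|\ell_{il}|$, and let $q$ be a large even integer. In Steps 2 and 3, implied constants may depend on everything except $q$.

The *cells* are the $q^d$ open cubes of the grid of mesh $1/q$ in $\mathbb T^d$. Since $q$ is even, no cell is its own negative. Put
$$\Lambda_i=\prod_{l=1}^d\big(\ell_{il}\mathbb Z/Lq\mathbb Z\big),\qquad|\Lambda_i|=(Lq)^d/V_i .$$
To $z\in\Lambda_i$ attach the *tile*
$$\prod_{l=1}^d\Big\{\frac{z_l+\ell_{il}u}{Lq}:0<u<1\Big\}\subset\mathbb T^d .$$
For fixed $i$ the tiles are disjoint and have measure $1/|\Lambda_i|$. Each lies in one cell, and each cell contains $O(1)$ of them.

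For $\theta=(\theta_1,\dots,\theta_d)\in((\mathbb Z/Lq\mathbb Z)^k)^d$ put $\pi_i\theta=(a_i\cdot\theta_l)_{l\le d}$. Let $\Theta$ be the group of those $\theta$ with $\pi_i\theta\in\Lambda_i$ for all $i$. For $\theta$ uniform in $\Theta$, $i\ne j$, $z\in\Lambda_i$ and $z'\in\Lambda_j$, we claim that
$$\mathbb P(\pi_i\theta=z)=|\Lambda_i|^{-1}\asymp q^{-d},\qquad\mathbb P(\pi_i\theta=z,\ \pi_j\theta=z')=O(q^{-2d}). \tag{3.2}$$

Indeed, $\Theta$ contains $(m_1v_1,\dots,m_dv_d)$ for all integers $m_l$. So $\pi_i:\Theta\to\Lambda_i$ is a surjective homomorphism, which gives the first claim.

Also, $\Theta$ contains every $\theta$ whose entries are divisible by $L$. Let $\Delta$ be a nonzero $2\times2$ minor of the matrix with rows $a_i,a_j$. Then the image of the homomorphism $(\pi_i,\pi_j)$ contains $L\Delta(\mathbb Z/Lq\mathbb Z)^{2d}$, which has at least $(q/|\Delta|)^{2d}$ elements. This gives the second claim.

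**Step 3: a matching.** From each pair of opposite cells choose one, and give it a uniformly random colour from $\mathcal C$, independently for different pairs. Give the opposite cell the opposite colour. Call $z\in\Lambda_i$ *good* if its tile lies in a cell with colour in $J_i$. Call $\theta\in\Theta$ good if every $\pi_i\theta$ is good. Put
$$\Pi=\prod_i\rho_i,\qquad B=\min_i\rho_i|\Lambda_i|\asymp q^d .$$

Take the disjoint union of the $\Lambda_i$ as a vertex set. Let each good $\theta$ contribute weight $B/(\Pi|\Theta|)$ to the edge $\{\pi_1\theta,\dots,\pi_r\theta\}$. By (3.2), the edges through two given vertices have total weight $O(q^{-d})$.

Say that two vertices *collide* if their tiles lie in equal or opposite cells. Vertices of which no two collide are good independently, with probability $\rho_j$ for a vertex of $\Lambda_j$. By (3.2), for $j\neq j'$ the vertices $\pi_j\theta$ and $\pi_{j'}\theta$ collide for a proportion $O(q^{-d})$ of all $\theta$. So the expected total weight is $B(1+O(q^{-d}))$.

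For $z\in\Lambda_i$, let $X_z$ be the proportion of $\theta\in\Theta\cap\pi_i^{-1}(z)$ such that $\pi_j\theta$ is good for all $j\ne i$. The load of $z$ is at most
$$\frac{BX_z}{\Pi|\Lambda_i|}\le\frac{\rho_iX_z}{\Pi}.$$

Choose $z$ uniformly in $\Lambda_i$, and then $\theta,\theta'$ independently and uniformly in $\Theta\cap\pi_i^{-1}(z)$. Each of $\theta,\theta'$ is uniform in $\Theta$. Given $\theta$, each $\pi_j\theta'$ with $j\ne i$ takes any particular value with probability $O(q^{-d})$, by (3.2). So, with probability $1-O(q^{-d})$, no two of the $2r-2$ vertices $\pi_j\theta,\pi_j\theta'$ $(j\ne i)$ collide. Averaging over $z$ and the colouring, we get
$$\mathbb EX_z=\Pi/\rho_i+O(q^{-d}),\qquad\mathbb EX_z^2=(\Pi/\rho_i)^2+O(q^{-d}).$$
Thus $\mathbb E|\rho_iX_z/\Pi-1|=O(q^{-d/2})$. The *excess*, meaning the sum over all vertices of $(\text{load}-1)_+$, therefore has expectation $O(q^{d/2})$.

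Fix a colouring for which the total weight minus the excess is at least $B-O(q^{d/2})$. Visit the vertices in turn, lowering the weights at each overloaded vertex until its load is $1$. The total weight lost is at most the excess. Theorem 2.4 now gives at least $(1-o(1))B$ disjoint edges as $q\to\infty$.

Keep $b^d$ of these edges, where $b$ is an integer with $(1-o(1))B\le b^d\le B$. Choose a good element $\theta^\nu$, $\nu\in[b]^d$, producing each of them. Let $U_{a_i}$ be the union of the $b^d$ distinct tiles attached to the vertices $\pi_i\theta^\nu$, and put $U_{-a_i}=-U_{a_i}$. By (3.1), we can fix $q$ so large that
$$(1-\eta)\rho_a\le|U_a|\le\rho_a\qquad(a\in S). \tag{3.3}$$
For every $a\in S$, the set $U_a$ lies in cells with colours in $J_a$. Hence
$$J_a\cap J_{a'}=\emptyset\ \Longrightarrow\ U_a\cap U_{a'}=\emptyset. \tag{3.4}$$

**Step 4: a $d$-dimensional sequence.** Everything chosen so far is now fixed. Let $n\to\infty$ and put $D=bn$. Define $\Phi:[D]^d\to\mathbb T^k$ by
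$$\Phi(n\nu+m)=\frac1{Lq}\sum_{l=1}^d\Big(m_l\theta^\nu_l+\frac{m_l^2}{2n}v_l\Big),\qquad\nu\in[b]^d,\ m\in[n]^d .$$
For $\mathbf x\in\mathbb T^d$ put
$$\mathbf P_a(\mathbf x)=D^{-d/2}\sum_{\mathbf j\in[D]^d}e\big(a\cdot\Phi(\mathbf j)-\mathbf j\cdot\mathbf x\big).$$

The block $\nu$ contributes to $\mathbf P_{a_i}$ the factor $b^{-d/2}e(-n\nu\cdot\mathbf x)$ times a product of $d$ sums as in Lemma 2.1. Their parameters are $\alpha=\ell_{il}/(Lq)$ and $\beta=a_i\cdot\theta_l^\nu/(Lq)$. So the modulus of this contribution tends in $L^2$ to $(|\Lambda_i|/b^d)^{1/2}$ times the indicator of the tile of $\pi_i\theta^\nu$. These tiles are disjoint, so (2.1) gives
$$|\mathbf P_a|\to|U_a|^{-1/2}1_{U_a}\quad\text{in }L^2(\mathbb T^d) \tag{3.5}$$
for $a=a_i$. The same holds for $a=-a_i$, because $\mathbf P_{-a}(\mathbf x)=\overline{\mathbf P_a(-\mathbf x)}$.

For any nonzero $a\in\mathbb Z^k$, some $a\cdot v_l$ is nonzero. By van der Corput's second derivative test, the sum of $e(a\cdot\Phi)$ over the corresponding variable $m_l$ is $O_a(\sqrt n)$. By Weyl's criterion, the values of $\Phi$ equidistribute in $\mathbb T^k$.

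**Step 5: one dimension.** For $N=D^d$ put
$$\phi_N(j_1+Dj_2+\dots+D^{d-1}j_d)=\Phi(j_1,\dots,j_d).$$
Then (a) holds along these $N$, and $P_a=\mathbf P_a\circ\Gamma_D$. By (3.5) we may apply Lemma 2.3 to $|\mathbf P_a|^2$. Taking square roots gives
$$\big\|\,|P_a|-|U_a|^{-1/2}1_{U_a}\circ\Gamma_D\big\|_2\to0 .$$
Now (2.1), (3.4) and the first part of Lemma 2.3 give, uniformly for $S'$ and $c_a$ as in (b),
$$\Big\|\sum_{a\in S'}c_aP_a\Big\|_1=\sum_{a\in S'}|c_a|\,|U_a|^{1/2}+o(1).$$
Since $\sum_{S'}\rho_a\le1$, we have $\sum_{S'}|c_a|\sqrt{\rho_a}\le1$. So by (3.3) the right side is within $\eta+o(1)$ of $\sum_{S'}|c_a|\sqrt{\rho_a}$.

For general $N$, take the largest $(bn)^d\le N$ and extend that map arbitrarily. This adds $o(N)$ terms and changes each $P_a$ by $o(1)$ in $L^2$. So (a) and (b) hold. ∎

## 4. Proof of Theorem 4

Fix $0<\varepsilon<1/4$ and put $Y=[\varepsilon,1/2]$. Since $|Q_s(x,-y)|=|Q_s(-x,y)|$ and $\omega$ is even, it suffices to treat $y\in Y$.

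### An integer-valued function whose modes live on intervals

**Proposition 4.1.** *For every $0<\eta<1$ there exist*

- *integers $k\ge2$ and $H\ge1$, and a function $f:\mathbb T^k\to\{0,\dots,H\}$ with Jordan measurable level sets,*
- *a finite set $S=-S\subset\mathbb Z^k$ of primitive vectors,*
- *for each $a\in S$, a number $\mu_a=\mu_{-a}\ge0$ and a closed, possibly empty, interval $I_a\subset Y$,*

*with the following properties. Write $S_y=\{a\in S:y\in I_a\}$.*

(i) *For every $y\in Y$, we have $\big\|\,|\widehat{e(yf)}|-\mu1_{S_y}\big\|_{\ell^2(\mathbb Z^k)}\le\eta$.*

(ii) *If $I_a$ and $I_{-a}$ are both nonempty, then both contain $1/2$.*

(iii) *The set $I_a\cup I_{-a}$ is nonempty and has diameter at most $\eta$.*

*Proof.* We choose, in this order, a large integer $M$, a large integer $k$, a small $\delta\in(0,1)$ and a large $\lambda\ge1$. The notation $o(1)$ refers to $\lambda\to\infty$. For $u\in[0,1)^k$ put
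$$g(u)=\lambda\sum_{l=1}^k\Big(u_l+\frac\delta2u_l^2\Big),\qquad f=\lfloor g\rfloor .$$
Then $f$ is nonnegative and bounded, and its level sets are Jordan measurable.

*Removing the floor.* Let $\gamma(t)=\int_0^1e(-tv)\,dv$. Its modulus is even and at most $\min(1,1/|t|)$. The periodic function $e(-y\{v\})$, where $\{v\}$ is the fractional part, has Fourier coefficients $\gamma(y+m)$.

As a function of $u_1$, $g$ has derivative at least $\lambda$ and a range of length at most $2\lambda$. So the distribution of $g$ modulo $1$ has density at most $3$. Since $e(yf)=e(yg)e(-y\{g\})$, we get
$$\Big\|e(yf)-\sum_{|m|\le M}\gamma(y+m)\,e\big((y+m)g\big)\Big\|_2=O(M^{-1/2})\qquad(y\in Y), \tag{4.1}$$
with an absolute constant.

*The individual terms.* Let $\mathcal T=\{y+m:y\in Y,\ |m|\le M\}$. Every $t\in\mathcal T$ satisfies $\varepsilon\le|t|\le M+1$. For such $t$ put
$$C_t=\mathbb Z^k\cap\lambda t[1,1+\delta]^k,\qquad \Lambda=\lambda\delta|t| ,$$
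so that $\Lambda$ is the side of the cube. Lemma 2.2, applied in each coordinate, gives
$$\big\|\,|\widehat{e(tg)}|-\Lambda^{-k/2}1_{C_t}\big\|_2=o(1)$$
uniformly in $t\in\mathcal T$.

Let $C_t^*$ be the set of primitive vectors in $C_t$. Any other vector of $C_t$ is divisible by an integer $p$ with $2\le p\le2\Lambda/\delta$. At most $(\Lambda/p+1)^k$ vectors of $C_t$ are divisible by $p$. Treating $p\le\Lambda/2$ and $p>\Lambda/2$ separately, we find
$$|C_t\setminus C_t^*|\le\zeta_k\Lambda^k+3^k\cdot\frac{2\Lambda}{\delta}=(\zeta_k+o(1))\Lambda^k,\qquad\text{where }\zeta_k=\sum_{p=2}^\infty\Big(\frac3{2p}\Big)^k .$$
Note that $\zeta_k\to0$ as $k\to\infty$.

Let $S=\bigcup_{t\in\mathcal T}(C_t^*\cup-C_t^*)$, a finite set. For $a\in S$ with first coordinate $a^{(1)}$, define
$$\mu_a=|\gamma(a^{(1)}/\lambda)|\,\big(\delta|a^{(1)}|\big)^{-k/2}.$$
This is even in $a$. If $a\in C_t^*$, then $a^{(1)}=\kappa\lambda t$ for some $\kappa\in[1,1+\delta]$, and $\mu_a=\Lambda^{-k/2}\kappa^{-k/2}|\gamma(\kappa t)|$. Put
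$$\xi=\sup_{t\in\mathcal T,\ 1\le\kappa\le1+\delta}\Big|\kappa^{-k/2}|\gamma(\kappa t)|-|\gamma(t)|\Big| .$$
For fixed $M$ and $k$, this tends to $0$ with $\delta$. Since $|C_t|\le(\Lambda+1)^k$, the preceding estimates give
$$\big\|\,|\gamma(t)\widehat{e(tg)}|-\mu1_{C_t^*}\big\|_2\le\sqrt{\zeta_k}+\xi+o(1)\qquad\text{uniformly in }t\in\mathcal T. \tag{4.2}$$

*The intervals.* For $a\in S$ let
$$T_a=\{t\in\mathbb R:a\in\lambda t[1,1+\delta]^k\}.$$
This is a closed interval, and $T_{-a}=-T_a$. Its points all have the same sign, any two have ratio at most $1+\delta$, and one has modulus at most $M+1$. So its length is at most $\delta(M+1)$. We require $\delta(M+1)<\min(\varepsilon,\eta)$.

Then $T_a$ meets at most one of the intervals $Y+m$. Hence
$$I_a=\{y\in Y:\ y+m\in T_a\text{ for some }|m|\le M\}$$
is either empty or a closed interval of length less than $\eta$. Also $S_y$ is the disjoint union of the sets $C^*_{y+m}$ with $|m|\le M$.

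By (4.1), (4.2) and (2.1), the norm in (i) is at most
$$O(M^{-1/2})+(2M+1)\big(\sqrt{\zeta_k}+\xi+o(1)\big).$$
This is less than $\eta$ when the parameters are chosen in the stated order.

For (ii), suppose $y+m\in T_a$ and $y'+m'\in T_{-a}$, where $y,y'\in Y$ and $|m|,|m'|\le M$. Since $T_a$ has length less than $\varepsilon$, it lies in $(m,m+1)$. It contains $-y'-m'$, so $m'=-m-1$. Thus $T_a$ contains both $m+y$ and $m+1-y'$, and therefore contains $m+1/2$. It follows that $T_{-a}$ contains $m'+1/2$. This proves (ii).

Property (iii) follows from the definition of $S$, the length bound and (ii). ∎

### Colouring the intervals

Apply Proposition 4.1 with a small $\eta$, and put
$$\eta'=\sup\{|\omega(y)-\omega(y')|:|y-y'|\le\eta\}.$$
For each pair $\{a,-a\}\subset S$, let $\omega_a=\omega_{-a}$ be the value of $\omega$ at some point of $I_a\cup I_{-a}$. By (iii), $|\omega_a-\omega(y)|\le\eta'$ for $a\in S_y$. By (i) and Parseval,
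$$1-\eta\le\|\mu1_{S_y}\|_2\le1+\eta\qquad(y\in Y). \tag{4.3}$$

For a large integer $K$ put
$$w_a=\frac{\omega_a\mu_a}{1+2\eta},\qquad n_a=\lfloor2Kw_a^2\rfloor+1,\qquad\rho_a=\frac{n_a}{2K}.$$
By (4.3), $\sum_{a\in S_y}w_a^2\le(1+\eta)^2/(1+2\eta)^2<1$. Since $S$ is finite, we can fix $K$ so that
$$\sum_{a\in S_y}n_a\le2K\quad(y\in Y),\qquad\sum_{a\in S}(\sqrt{\rho_a}-w_a)^2\le\eta^2. \tag{4.4}$$

**Lemma 4.2.** *There are sets $J_a\subset\mathcal C$ with $|J_a|=n_a$ and $J_{-a}=-J_a$ such that, for every $y\in Y$, the sets $J_a$ $(a\in S_y)$ are pairwise disjoint.*

*Proof.* First consider the pairs $\{a,-a\}$ for which both intervals are nonempty. By (ii), all their members lie in $S_{1/2}$. Choose one representative from each such pair. By (4.4), the representatives have $\sum n_a\le K$. Give them disjoint sets of positive colours, and give their negatives the opposite sets.

Now treat the remaining $a$ with $I_a\ne\emptyset$, in nonincreasing order of the right endpoint of $I_a$. Suppose we reach $a$, and let $y$ be that endpoint. Every previously treated interval that meets $I_a$ has right endpoint at least $y$, and so contains $y$. By (4.4), those intervals use at most $2K-n_a$ colours. Choose $J_a$ among the other colours and put $J_{-a}=-J_a$. The second assignment creates no conflict, because $I_{-a}=\emptyset$. ∎

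### Completion of the proof

Apply Proposition 3.1 to these sets $J_a$, and define
$$s(j)=f(\phi_N(j))\in\{0,\dots,H\}.$$
The bound $H$ does not depend on $N$.

For $y\in Y$ let $c_a=\widehat{e(yf)}(a)$ and $G_y(u)=\sum_{a\in S_y}c_ae(a\cdot u)$. By (i), $\|e(yf)-G_y\|_2\le\eta$.

The functions $|e(yf)-G_y|^2$ are linear combinations, with bounded coefficients, of a fixed finite family of Riemann integrable functions. Indeed, $f$ takes finitely many values and $S$ is finite. So Proposition 3.1(a) applies to them uniformly in $y$. By Parseval, for all large $N$ and all $y\in Y$,
$$\int\Big|Q_s(-x,y)-\sum_{a\in S_y}c_aP_a(x)\Big|^2dx=\frac1N\sum_{j\in[N]}\big|e(ys(j))-G_y(\phi_N(j))\big|^2\le4\eta^2 .$$

Proposition 3.1(b) and Lemma 4.2 now give the first equality below. The second follows from (i), (4.3), (4.4) and Cauchy–Schwarz, and the third from (4.3):
$$\int|Q_s(x,y)|\,dx=\sum_{a\in S_y}|c_a|\sqrt{\rho_a}+O(\eta)=\sum_{a\in S_y}\omega_a\mu_a^2+O(\eta)=\omega(y)+O(\eta+\eta').$$
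The implied constants are absolute, and $\eta'\to0$ as $\eta\to0$. Taking $\eta$ small proves Theorem 4. ∎

## 5. Proof of Theorem 1

We restrict $Q_s$ to a line $x=py$ with $p$ large.

**Lemma 5.1.** *Let $\omega,\varepsilon,H,s$ be as in Theorem 4. Let $p\ge2\pi H/\varepsilon$ be an integer, and put $P(y)=Q_s(py,y)$. Let $I$ be an interval of length $1/p$. Then*
$$p\int_I|P|^2\le(1+\varepsilon)^2. \tag{5.1}$$
*If $I$ contains a point $y_0$ with $\|y_0\|\ge\varepsilon$, then*
$$\Big|\,p\int_I|P|-\omega(y_0)\Big|\le2\varepsilon. \tag{5.2}$$
*If in addition $\omega(y_0)=1$, then*
$$p\int_I\big||P|^2-1\big|\le6\sqrt\varepsilon. \tag{5.3}$$

*Proof.* For any $y,y_0\in I$,
$$|P(y)-Q_s(py,y_0)|\le\int_I|\partial_2Q_s(py,t)|\,dt .$$
As $y$ runs over $I$, the point $py$ runs once round $\mathbb T$. By Parseval, $\|\partial_2Q_s(\cdot,t)\|_2\le2\pi H$. By Minkowski's inequality, the left side therefore has norm at most $2\pi H/p\le\varepsilon$ in $L^2(I,p\,dy)$. This gives (5.1) and (5.2).

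If $\omega(y_0)=1$, these two estimates give
$$p\int_I(|P|-1)^2\le(1+\varepsilon)^2-2(1-2\varepsilon)+1\le7\varepsilon .$$
By Cauchy–Schwarz, the left side of (5.3) is at most $(2+\varepsilon)\sqrt{7\varepsilon}\le6\sqrt\varepsilon$. ∎

**The $L^1$ norm.** Take $\omega\equiv1$, $N=n$ and $p=\lceil2\pi H/\varepsilon\rceil$. Since $p>H$, the set
$$A=\{pj+s(j):j\in[n]\}\subset[0,pn]$$
has $n$ elements, and $\sum_{a\in A}e(ay)=\sqrt n\,P(y)$. The intervals of the grid of mesh $1/p$ that meet $\{\|y\|\ge\varepsilon\}$ have total length at least $1-2\varepsilon$. By (5.2), $\|P\|_1\ge(1-2\varepsilon)^2$. Since $p$ does not depend on $n$ and $\varepsilon$ is arbitrary, this proves the assertions about the $L^1$ norm.

**The Mahler measure.** We use two known facts.

- $M(z_1+\dots+z_m)\ge c\sqrt m$ for an absolute constant $c>0$ [15].
- For a nonzero polynomial $F$ in $r$ variables, $M(F(z,z^D,\dots,z^{D^{r-1}}))\to M(F)$ as $D\to\infty$ [11].

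Fix a small $\varepsilon>0$ and put $m=\lfloor\varepsilon n\rfloor$. Since $\beta_{n-m}\to1$, there are polynomials $G$ with $n-m$ terms, each with coefficient $1$, such that $|G|/\sqrt{n-m}\to1$ in $L^2$. So the set $E=\{|G|\ge(1-\varepsilon)\sqrt{n-m}\}$ has measure $1-o(1)$.

Let $F=G(z)+w(z_1+\dots+z_m)$. Jensen's formula in the variable $w$ gives
$$\begin{aligned}\log M(F)&=\int\log\max\big(|G(z)|,|z_1+\dots+z_m|\big)\\&\ge|E|\log\big((1-\varepsilon)\sqrt{n-m}\big)+(1-|E|)\log(c\sqrt m).\end{aligned}$$
Hence $M(F)\ge((1-\varepsilon)^{3/2}-o(1))\sqrt n$. For large $D$, the one-variable specialization of $F$ has exactly $n$ terms, each with coefficient $1$, and its Mahler measure is arbitrarily close to $M(F)$. Let $\varepsilon\to0$. The matching upper bound is $M(\cdot)\le\|\cdot\|_2$. ∎

## 6. Rank-one transformations

### The construction

We choose, for each $n\ge0$, a pair $(\omega_n,\varepsilon_n)$ as in Theorem 4, with the corresponding bound $H_n$ and a sequence $s_n$ of length $N_n\ge2$. We also choose integers $h_n,p_n$ such that
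$$h_n\ge2\pi H_n/\varepsilon_n,\qquad p_n\in\{h_n+H_n,\ 2h_n\},\qquad h_{n+1}=N_np_n. \tag{6.1}$$
Throughout, $\varepsilon_n=c\,4^{-n}$ for a constant $0<c<1/4$. Note that $p_n\ge h_n+H_n$ and $1/p_n\le\varepsilon_n$.

The order of the choices matters. Start with $\omega_0$, obtain $H_0$, and choose $h_0$ large. Suppose that $\omega_n,H_n,h_n$ and $s_0,\dots,s_{n-1}$ are known. Then:

1. Choose $p_n$ and $\omega_{n+1}$, and obtain $H_{n+1}$ from Theorem 4.
2. Choose $N_n$ so large that Theorem 4 supplies $s_n$ and $N_np_n\ge2\pi H_{n+1}/\varepsilon_{n+1}$.

The second step is possible because $H_n$ does not depend on $N_n$.

Now cut and stack. Tower $n$ consists of $h_n$ disjoint intervals $B_n,TB_n,\dots,T^{h_n-1}B_n$ of equal length, and $T$ translates each to the next. Cut the tower into $N_n$ columns of equal width. Put the base of column $j$ at height
$$t_n(j)=jp_n+s_n(j)-s_n(0)$$
in a tower of height $h_{n+1}$, and fill the unoccupied levels with new intervals. The columns fit, since $t_n(0)=0$, $t_n(j+1)-t_n(j)\ge h_n$ and $t_n(N_n-1)+h_n\le h_{n+1}$.

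This defines a rank-one transformation $T$ of the union $X$ of the towers, preserving Lebesgue measure $\mu$. As for any rank-one construction, $T$ is invertible, conservative and ergodic, and the spans of the indicators of the levels increase to a dense subspace of $L^2(X)$. We have
$$\mu(X)=h_0\mu(B_0)\prod_{n}p_n/h_n .$$
If $p_n=h_n+H_n$ for all $n$, then $p_n/h_n\le1+\varepsilon_n$, so $\mu(X)$ is finite and we normalize it to be $1$. If $p_n=2h_n$ for all $n$, then $\mu(X)=\infty$.

### The spectral measure

Let $Uf=f\circ T^{-1}$ and $f_n=\mu(B_n)^{-1/2}1_{B_n}$. Put
$$P_n(y)=N_n^{-1/2}\sum_{j\in[N_n]}e(t_n(j)y),\qquad G_n=P_0\cdots P_{n-1},\qquad R_n=|G_n|^2 .$$
Then $|P_n(y)|=|Q_{s_n}(p_ny,y)|$, so Lemma 5.1 applies to $P_n$. Also
$$f_n=N_n^{-1/2}\sum_jU^{t_n(j)}f_{n+1}. \tag{6.2}$$
If $A_n\subset[h_n]$ is the set of heights of the levels of tower $n$ that make up $B_0$, then $G_n(y)=|A_n|^{-1/2}\sum_{t\in A_n}e(ty)$. In particular $\int R_n=1$.

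The Riesz product formula in the next lemma is standard [3, 4, 10]. We include its proof.

**Lemma 6.1.** *The spectral measure $\sigma$ of $f_0$ is the weak limit of $R_n(y)\,dy$. If $\omega_n\equiv1$ for infinitely many $n$, then every eigenfunction of $U$ in $L^2(X)$ is constant, and $f_0$ is a cyclic vector.*

*Proof.* For $m\ge0$, the number $\langle U^mf_0,f_0\rangle=\mu(T^mB_0\cap B_0)/\mu(B_0)$ differs from
$$\int e(my)R_n(y)\,dy=\frac{|(A_n+m)\cap A_n|}{|A_n|}$$
by at most $m/|A_n|$, since only the top $m$ levels of tower $n$ can contribute to the difference. As $|A_n|\to\infty$, the first claim follows.

Suppose $U\psi=e(y)\psi$ and $\|\psi\|_2=1$. The projection of $\psi$ to the span of the levels of tower $n$ has squared norm $h_n|\langle f_n,\psi\rangle|^2$, and this tends to $1$. By (6.2), $|\langle f_n,\psi\rangle|=|P_n(y)|\,|\langle f_{n+1},\psi\rangle|$. Since $h_{n+1}\ge N_nh_n$, we obtain
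$$\liminf_{n}|P_n(y)|^2/N_n\ge1. \tag{6.3}$$

Suppose $y\ne0$, and take a large $n$ with $\omega_n\equiv1$. By Theorem 4, $Q=Q_{s_n}(\cdot,y)$ satisfies $\||Q|-1\|_2^2\le2\varepsilon_n$. Hence $\||Q|^2-1\|_1\le3\sqrt{\varepsilon_n}$. The polynomial $|Q|^2-1$ has fewer than $2N_n$ nonzero Fourier coefficients, so
$$|P_n(y)|^2\le\|Q\|_\infty^2\le1+6N_n\sqrt{\varepsilon_n}.$$
This contradicts (6.3), because $N_n\ge2$. So $y=0$, and $\psi$ is constant by ergodicity.

Thus no spectral measure has an atom outside $0$. The polynomial $P_n$ has finitely many zeros and $P_n(0)\ne0$. So $P_n$ is nonzero almost everywhere for the spectral measure of $f_{n+1}$. By (6.2), $f_n$ and $f_{n+1}$ generate the same cyclic subspace. This common subspace contains the indicator of every level of every tower, so it is $L^2(X)$. ∎

The functions $R_n$ may have high peaks. The next lemma shows that this does no harm, because the estimates of Lemma 5.1 hold on each interval of length $1/p_n$ separately.

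**Lemma 6.2.** *Let $Z$ be a union of intervals of the grid of mesh $1/p_n$. Let $W\ge0$ have mean at most $w$ on each of these intervals. Then*
$$\int_ZR_nW\le14\,w\Big(\int_ZR_n\Big)^{1/2}.$$

*Proof.* On each such interval $I$,
$$\sup_IR_n\le p_n\int_IR_n+2\int_I|G_n||G_n'| .$$
Moreover $\|G_n'\|_2\le2\pi h_n\le2\pi p_n$. Put $m=\int_ZR_n\le1$. Then
$$\int_ZR_nW\le\frac w{p_n}\sum_I\sup_IR_n\le w\,(m+4\pi\sqrt m)\le14\,w\sqrt m .\qquad∎$$

Let $F_n=\{y:\|y\|\ge\varepsilon_n,\ \omega_n(y)=1\}$. Apply (5.3) and Lemma 6.2 to the grid intervals that meet $F_n$. Since $R_{n+1}=R_n|P_n|^2$, we get
$$\int_{F_n}\big||P_n|^2-1\big|\le6\sqrt{\varepsilon_n},\qquad\int_{F_n}|R_{n+1}-R_n|\le84\sqrt{\varepsilon_n}. \tag{6.4}$$

### Proof of Theorem 2

Take $\omega_n\equiv1$ for all $n$. By the second estimate in (6.4), $R_n$ converges in $L^1$ on every compact subset of $\mathbb T\setminus\{0\}$. Call the limit $R_\infty$. By Lemma 6.1,
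$$\sigma=\sigma(\{0\})\,\delta_0+R_\infty(y)\,dy. \tag{6.5}$$

By the first estimate in (6.4), $\sum_n||P_n|^2-1|<\infty$ almost everywhere. Each $P_n$ has only finitely many zeros. Therefore $R_\infty=\prod_n|P_n|^2>0$ almost everywhere.

By Lemma 6.1, $U$ is unitarily equivalent to multiplication by $e(y)$ on $L^2(\sigma)$, and an atom at $0$ corresponds exactly to the constant functions.

With $p_n=h_n+H_n$, the space is a probability space and $U$ has simple Lebesgue spectrum on $L^2_0$. This proves (a).

With $p_n=2h_n$, the space is isomorphic to $\mathbb R$ with Lebesgue measure. No nonzero constant lies in $L^2$, so there is no atom. This proves (b). ∎

### Proof of Theorem 3

Take $p_n=h_n+H_n$. Fix a continuous $\chi:[0,\infty)\to[0,1]$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put $\omega_0\equiv0$. For odd $n$ put
$$\omega_n\equiv1,\qquad\omega_{n+1}=\chi(4^nR_n).$$
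This respects the order of choices, since $R_n$ is known before $\omega_{n+1}$ is chosen. The function $\omega_{n+1}$ is continuous and even. For odd $n$ we also take $N_n$ so large that $R_n$ varies by at most $4^{-n}$ on every interval of length $1/p_{n+1}$. This is possible because $p_{n+1}\ge N_n$.

*Absolute continuity.* Fix $\alpha>0$ and put $\Omega=\{\|y\|\ge\alpha\}$. Let $n$ be odd and so large that $\varepsilon_n+\varepsilon_{n+1}\le\alpha$. By (6.4),
$$\int_{\|y\|\ge\varepsilon_n}|R_{n+1}-R_n|\le84\sqrt{\varepsilon_n},\qquad\int_{\Omega\cap\{R_n\ge2\cdot4^{-n}\}}|R_{n+2}-R_{n+1}|\le84\sqrt{\varepsilon_{n+1}} .$$

Let $Z$ be the union of the intervals of the grid of mesh $1/p_{n+1}$ that meet $\Omega\cap\{R_n<2\cdot4^{-n}\}$. On $Z$ we have $R_n\le3\cdot4^{-n}$ and $\|y\|\ge\varepsilon_n$. Hence
$$\int_ZR_{n+1}\le3\cdot4^{-n}+84\sqrt{\varepsilon_n}=O(2^{-n}).$$
By (5.1), the function $||P_{n+1}|^2-1|$ has mean at most $3$ on every grid interval. Lemma 6.2 gives
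$$\int_Z|R_{n+2}-R_{n+1}|=O(2^{-n/2}).$$

All these bounds are summable. So the full sequence $(R_n)$ converges in $L^1(\Omega)$ for every $\alpha>0$, and (6.5) holds again. By Lemma 6.1, the spectrum on $L^2_0$ is simple, with spectral type $1_E\,dy$, where $E=\{R_\infty>0\}$. Since $L_0^2\ne\{0\}$, we have $|E|>0$.

*The set $E$ is small.* For odd $n$ put $Z_n=\{R_n\le4^{-n}\}$. By (5.2), $\int_{\|y\|\ge\varepsilon_0}|P_0|\le2\varepsilon_0$. So $Z_1=\{|P_0|\le1/2\}$ has measure $1-O(\varepsilon_0)$.

If $y\in Z_n$, $|P_n(y)|\le2$ and $|P_{n+1}(y)|\le1/8$, then $y\in Z_{n+2}$. By (6.4), the set $\{|P_n|>2\}$ has measure $O(\sqrt{\varepsilon_n})$. Since $\omega_{n+1}=0$ on $Z_n$, (5.2) gives
$$\int_{Z_n\cap\{\|y\|\ge\varepsilon_{n+1}\}}|P_{n+1}|\le2\varepsilon_{n+1}.$$
So $Z_n\cap\{|P_{n+1}|>1/8\}$ has measure $O(\varepsilon_{n+1})$.

Therefore $|Z_n\setminus Z_{n+2}|=O(\sqrt{\varepsilon_n})$, with an absolute constant. It follows that $\bigcap_{n\text{ odd}}Z_n$ has measure $1-O(\sqrt c)$. On this set $R_\infty=0$ almost everywhere. Thus $|E|=O(\sqrt c)$, which is less than $\delta$ when $c$ is small. ∎

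## References

1. e. H. el Abdalaoui, preprints on flat polynomials and the Banach problem, arXiv:1508.06439 and arXiv:2210.15480.
2. C. Aistleitner, *On a problem of Bourgain concerning the $L^1$-norm of exponential sums*, Math. Z. 275 (2013); arXiv:1211.4640.
3. J. Bourgain, *On the spectral type of Ornstein's class one transformations*, Israel J. Math. 84 (1993), 53–63.
4. J. R. Choksi and M. G. Nadkarni, *The maximal spectral type of a rank one transformation*, Canad. Math. Bull. 37 (1994), 29–36.
5. J. Kahn, *A linear programming perspective on the Frankl–Rödl–Pippenger theorem*, Random Structures Algorithms 8 (1996), 149–157.
6. A. Kanigowski and M. Lemańczyk, *Spectral theory of dynamical systems*, arXiv:2006.11616.
7. A. Katok and J.-P. Thouvenot, *Spectral properties and combinatorial constructions in ergodic theory*, Handbook of Dynamical Systems, vol. 1B, Elsevier, 2006.
8. J. L. King, *Joining-rank and the structure of finite rank mixing transformations*, J. Analyse Math. 51 (1988), 182–227.
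9. I. Klemes, *The spectral type of the staircase transformation*, Tohoku Math. J. 48 (1996).
10. I. Klemes and K. Reinhold, *Rank one transformations with singular spectral type*, Israel J. Math. 98 (1997), 1–14.
11. W. M. Lawton, *A problem of Boyd concerning geometric means of polynomials*, J. Number Theory 16 (1983), 356–362.
12. OpenAI, *Asymptotically minimal maxima of real Littlewood polynomials*, preprint, 23 September 2026, github.com/openai/math.
13. OpenAI, *A smooth three-torus diffeomorphism with simple Lebesgue spectrum*, preprint, 23 September 2026, github.com/openai/math.
14. A. A. Prikhod'ko, *On ergodic flows with simple Lebesgue spectrum*, Sb. Math. 211 (2020).
15. F. Rodriguez-Villegas, R. Toledano and J. D. Vaaler, *Estimates for Mahler's measure of a linear form*, Proc. Edinburgh Math. Soc. 47 (2004), 473–494.
16. T. Sanders, *The Wiener norm of lifts of dense Sidon sets*, arXiv:2609.31335.
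17. S. M. Ulam, *A Collection of Mathematical Problems*, Interscience, 1960, p. 76.
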